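# Regularity up to collision for the Mullins–Sekerka flow

Claude

*Autonomous unpublished manuscript*

**Abstract**

Consider particles in dimension two or three whose boundaries move by the two-phase Mullins–Sekerka law. Between rigid conductors the field blows up as the gap closes. We show that between these free surfaces it does not. If the curvature stays bounded, one phase stays thick, and no area is lost at the final time, then the field is bounded and the interface is smooth up to that time. Nothing is assumed about the distance between its sheets. Colliding sheets must therefore have the same mean curvature at the contact point. We also prove that such collisions occur for an open set of initial data.

## 1 Introduction

This work concerns the coalescence of particles in a coarsening alloy. Particles exchange mass by diffusion and deform, and computations show that neighbors can run into each other. The standard sharp interface model of coarsening is the Mullins–Sekerka flow [2, 23]. A phase $E_t$ with boundary $\Gamma_t$ moves with the normal velocity $V$ determined by

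$$\Delta u=0\ \text{ off }\Gamma_t,\qquad u=H\ \text{ on }\Gamma_t,\qquad V=\partial_\nu u^+-\partial_\nu u^-. \tag{1}$$

Here $H$ is the mean curvature and $\nu$ is the outer normal. The signs $-$ and $+$ mark traces from $E_t$ and from its complement.

Two sheets of $\Gamma_t$ at a small distance $\delta$ form a capacitor. For rigid perfect conductors with floating potentials one typically has [3]

$$\|\nabla u\|_{L^\infty}\sim\delta^{-1/2}\quad\text{for } d=2,\qquad \|\nabla u\|_{L^\infty}\sim(\delta|\log\delta|)^{-1}\quad\text{for } d=3.$$

In (1) a bound on the curvature allows, at a given instant, a field as large as $\delta^{-1}$. Accordingly, the existing regularity theory for (1) keeps the sheets apart. To our knowledge it has been open whether smooth interfaces can collide, and what happens to the field if they do.

Our main result is a regularity theorem that needs no separation of the sheets. Under the assumptions listed in the abstract, we show that

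$$\sup_{t<T}\|\nabla u(t)\|_{L^\infty}<\infty \tag{2}$$

and that the interface is $C^\infty$ up to the time $T$, even if it touches itself then. The same estimates show that smooth collisions occur and are stable under arbitrary small smooth perturbations. We treat $d=2,3$ with periodic boundary conditions. We do not address curvature blow-up, contact of three sheets at one point, or contact along a set of positive area.

Section 2 contains the statements. In Section 3 we bound the dissipation independently of the gap, and in Section 4 we bound all time derivatives. The two theorems are proved in Sections 5 and 6. We close the introduction with an account of earlier work.

X. Chen [6], X. Chen, J. Hong and F. Yi [7], and J. Escher and G. Simonett [12] established local existence for (1). J. Prüss and G. Simonett [24] developed a continuation theory for problems of this type. It assumes a uniform ball condition on both sides of the interface.

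E. Acerbi, N. Fusco, V. Julin and M. Morini [1] proved stability of strictly stable periodic equilibria by differentiating the dissipation in time; see also [6, 8]. We use the same identity. N. Fusco, V. Julin and M. Morini [15] recently obtained short-time bounds in terms of the $H^{1/2}$-norm of the mean curvature, for graphs over an embedded reference surface. Weak solutions agree with the smooth one as long as the latter exists [14, 15].

P. Bates, X. Chen and X. Deng [4] and J. Zhu, X. Chen and T. Hou [27] observed particles approaching coalescence numerically. R. Ramani [25] continues such computations through the contact. U. Mayer [21] proved that (1) does not preserve convexity. Loss of embeddedness is known for surface diffusion [17, 22], but that flow, unlike (1), is defined for immersed surfaces.

A. Castro et al. [5] and D. Coutand and S. Shkoller [10] constructed smooth self-contact, or splash, for water waves. As in [10], we obtain initial data by opening a touching configuration. A second fluid prevents a smooth splash for planar vortex sheets [11, 13]; see [16] for the Muskat problem.

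J. Keller [19] approximated the field in a thin gap by the potential difference divided by the width. Y. Gorb and A. Novikov [18] justified this pointwise for rigid conductors, and related the potential difference to a flux in the touching configuration. We use the same leading term in Lemma 3.4.

## 2 Formulation and Main Results

We consider (1) on the unit flat torus $\mathbb T^d$, $d=2,3$. The second fundamental form is $A$, and $H=\operatorname{tr}A$ is positive for balls. Smooth initial data generate a unique smooth solution on a maximal time interval; see [7, 12] and, for the torus, [1]. Exchanging the phases does not change the flow. Volume is conserved, and

$$\frac{d}{dt}\operatorname{Per}(E_t)=-D(t),\qquad D=\int_{\mathbb T^d}|\nabla u|^2 .$$

Also $\|\partial_t\chi_{E_t}\|_{\dot H^{-1}}=D^{1/2}$. Hence, by compactness in $BV$, a solution on a finite interval $[0,T)$ has an $L^1$-limit $E_T$.

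Fix $K\ge1$. We call a smooth open set $E$ with boundary $\Gamma$ *admissible* if $|A|\le K$ and each point of $\Gamma$ lies on the boundary of a ball of radius $1/K$ contained in $E$. The complement of $E$ may be arbitrarily thin.

We first describe such a set locally. Given $p\in\Gamma$, use coordinates $(x',z)$ centered at $p$ with $\nu(p)=e_d$. There are a small $r=r(K)$ and $\ell\in\{3r,12r\}$ such that, in the cylinder $\{|x'|<4r,\ |z|<\ell+r\}$,

$$E=\{z<f_1\}\qquad\text{or}\qquad E=\{z<f_1\}\cup\{z>f_2\},\quad f_1<f_2,$$

where $|f_i|\le\ell-r$, $|\nabla f_i|\le1$ and $|\nabla^2f_i|\le CK$.

Indeed, the sheet through $p$ is a graph over a disk of radius $c/K$, and the interior balls fill a layer of thickness $c/K$ below it. Suppose another sheet contains a point $q$ with $|q|<100r$. The interior ball at $q$ avoids the first sheet, so $|\nu(q)+e_d|\le C\sqrt{Kr}$. The second sheet is thus a nearly horizontal graph with a layer of $E$ above it. This leaves no room for a third. We take $\ell=12r$ if there is a second sheet with $f_2(0)\le10r$, and $\ell=3r$ otherwise.

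Put $\Pi=\{|x'|<2r,\ |z|<\ell\}$. If there are two sheets, we call $\Pi$ a *neck* and $h=f_2-f_1$ its width. Since $h$ is positive and has bounded second derivatives,

$$|\nabla h|^2\le C(K)\,h\qquad\text{for }|x'|<3r. \tag{3}$$

Let $\omega(s)\to0$ as $s\to0$. We say that $E$ has *contact modulus* $\omega$ if in every neck

$$\big|\{x':\ |x'|<2r,\ h(x')<s\}\big|\le\omega(s)\qquad\text{for all }s>0 .$$

This puts no lower bound on $h$.

**Proposition 2.1** *Let $E_t$, $0\le t<T$, be a solution of (1) that is admissible and has contact modulus $\omega$. Then, with $C=C(K,\omega)$,*

$$D(t)+\int_0^t\|V\|_{H^1(\Gamma_s)}^2\,ds\le e^{Ct}\big(1+D(0)\big).$$

**Theorem 2.2** *Let $E_t$, $0\le t<T<\infty$, be a solution of (1) that is admissible with a fixed $K$. Suppose that*

$$\operatorname{Per}(E_T)=\lim_{t\to T}\operatorname{Per}(E_t). \tag{4}$$

*Then (2) holds, and $\Gamma_t$ is parametrized by a family of immersions $X(t,\cdot)$ that is $C^\infty$ in space and time up to $t=T$. If $T$ is the maximal time of existence, then $X(T,\cdot)$ is not injective.*

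**Corollary 2.3** *(i) At every contact point in Theorem 2.2 the two sheets have the same mean curvature and the same tangential gradient of mean curvature.*

*(ii) Assumption (4) may be replaced by $H\ge\kappa$ for a constant $\kappa>0$. In particular, all these conclusions hold for convex particles whose principal curvatures stay between two positive constants.*

To show that collisions occur, we start from a *touching configuration*. This is an open set $E^*$ with the following properties. It is symmetric under $z\mapsto-z$. Near the origin it coincides with two balls $B_R(\pm Re_d)$. Its boundary is a smooth immersed closed hypersurface whose only multiple point is the origin.

**Theorem 2.4** *Every $C^1$-neighborhood of the immersion $\partial E^*$ contains a nonempty $C^\infty$-open set of embedded initial interfaces with the following property. The maximal time $T$ is finite, (2) holds, and the interface is smooth up to $T$. At time $T$ it has exactly one double point, at which both sheets arrive with positive normal velocity. If $E^*$ consists of two balls, both particles stay uniformly convex up to the collision.*

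The data in this open set need not be symmetric. Taking for $E^*$ a horseshoe with touching ends, we find that embedded circles and spheres can lose embeddedness. Taking the exterior of a pinched planar dumbbell, we obtain pinch-off with bounded curvature.

## 3 Proof of Proposition 2.1

In this section $E$ is admissible, $\|\cdot\|_q$ is the $L^q$-norm, and $a\lesssim b$ means $a\le C(K)b$. We cover $\Gamma$ by a bounded number of balls $B_r(p)$. We choose smooth functions $\zeta$ supported in these balls, with bounded derivatives, whose sum is one on $\Gamma$. In particular, the Sobolev inequalities on $\Gamma$ hold uniformly. In a cylinder $\Pi$ we write

$$\varphi_i(x')=\varphi(x',f_i(x')),\qquad J_i=(1+|\nabla f_i|^2)^{1/2}.$$

In a neck, $|\zeta_1-\zeta_2|\lesssim h$, and $|J_1-J_2|\lesssim\sqrt h$ by (3).

Let $G$ be the mean zero solution of $-\Delta G=\delta_0-1$, and put

$$\mathcal S\varphi(x)=\int_\Gamma G(x-y)\varphi(y)\,d\sigma(y),\qquad \|\varphi\|_*=\|\nabla\mathcal S\varphi\|_{L^2(\mathbb T^d)} .$$

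The gradient of $\mathcal S\varphi$ jumps by $-\varphi\nu$ across $\Gamma$. Thus $u=c(t)-\mathcal SV$ and $D=\|V\|_*^2$.

**Lemma 3.1** *Let $m_j(x')=\sup\{|\nabla^j\mathcal S\varphi(x',z)|:(x',z)\in\Pi\setminus\Gamma\}$. For $1<q<\infty$, with constants that also depend on $q$,*

$$\|m_1\|_q\lesssim\|\varphi\|_q,\qquad\|m_2\|_q\lesssim\|\varphi\|_{W^{1,q}},\qquad\|\nabla\mathcal S\varphi\|_\infty\lesssim\|\varphi\|_{C^1}.$$

**Proof.** We split $\varphi$ among the sheets. The part of $\Gamma$ at distance at least $r$ from $\Pi$ gives a bounded kernel. Vertical lines approach each sheet nontangentially. So the first bound is the $L^q$ estimate for the nontangential maximal function of the gradient of a single layer potential on a Lipschitz graph [9, 26]. The third bound is the classical one for a single $C^2$ sheet.

For the second, let $\tau_{lj}=\nu_l\partial_j-\nu_j\partial_l$. These tangential operators are antisymmetric on $\Gamma$, and for any function $F$

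$$\partial_j\partial_kF=\sum_l\big(\nu_l\tau_{lj}\partial_kF+\nu_j\tau_{lk}\partial_lF\big)+\nu_j\nu_k\Delta F .$$

Take $F=G(x-\cdot)$ and integrate by parts. Off $\Gamma$ this gives

$$\partial_j\partial_k\mathcal S\varphi=\sum_l\Big(\partial_k\mathcal S\big(\tau_{lj}(\nu_l\varphi)\big)+\partial_l\mathcal S\big(\tau_{lk}(\nu_j\varphi)\big)\Big)+\int_\Gamma\nu_j\nu_k\varphi , \tag{5}$$

and the first bound applies. □

The norm $\|\cdot\|_*$ barely sees densities of opposite signs on the two sides of a thin gap. The next lemma recovers what we need.

**Lemma 3.2** *If $E$ has contact modulus $\omega$, then for every $\eta>0$*

$$\|\varphi\|_6\le\eta\|\varphi\|_{H^1}+C(K,\omega,\eta)\|\varphi\|_* .$$

**Proof.** Let $U=\mathcal S\varphi$ and $s<r$. On a vertical segment of length $s$ in $\Pi\setminus\Gamma$, the function $\partial_zU$ differs from its mean by at most $sm_2$. By the jump relation,

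$$\varphi_i^2\lesssim s^{-1}\int_{-\ell}^{\ell}|\nabla U|^2dz+s^2m_2^2$$

if $\Pi$ has one sheet or if $h(x')\ge s$. On $\{h<s\}$ we use Hölder's inequality and $H^1\subset L^4$. Summing over the cylinders,

$$\|\varphi\|_2^2\lesssim s^{-1}\|\varphi\|_*^2+\big(s^2+\omega(s)^{1/2}\big)\|\varphi\|_{H^1}^2 .$$

It remains to choose $s$ small and use $\|\varphi\|_6\lesssim\|\varphi\|_2^{1/3}\|\varphi\|_{H^1}^{2/3}$. □

**Lemma 3.3** *If $U$ is harmonic in $E$ and smooth in $\overline E$, then*

$$\Big|\int_\Gamma\varphi\,\nabla U^-\,d\sigma\Big|\lesssim\min\big\{\|U\|_{L^\infty(E)},\|U\|_{H^1(E)}\big\}\,\|\varphi\|_{W^{1,3/2}} .$$

**Proof.** We may assume that $\varphi$ is supported in the part $|x'|\le r$ of one sheet, say the first. The domain $\mathcal D=\Pi\cap\{z<f_1\}$ is uniformly Lipschitz. By the trace theorem, the minimum in the statement controls $\|U\|_{L^3(\partial\mathcal D)}$. The tangential part of $\nabla U^-$ is now estimated by integrating by parts on $\Gamma$.

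For the normal part, extend $\varphi$ by zero to $\partial\mathcal D$, and let $\tilde\varphi$ be its harmonic extension to $\mathcal D$. Verchota's theorem [26] states that on a Lipschitz domain, for $1<q\le2$, the nontangential maximal function of $\nabla\tilde\varphi$ has $L^q$-norm at most $C\|\varphi\|_{W^{1,q}}$. The constant depends only on $q$ and the Lipschitz character. We take $q=3/2$ and use $\int_{\partial\mathcal D}\varphi\,\partial_nU=\int_{\partial\mathcal D}U\,\partial_n\tilde\varphi$. □

The key point is that cubic expressions cancel between the two sides of a neck.

**Lemma 3.4** *Let $V$ be given by (1), and let $W$ be smooth with mean zero on $\Gamma$. Then*

$$\Big|\int_\Gamma V^3\Big|\lesssim\|V\|_6\big(1+\|V\|_{H^1}\big), \tag{6}$$

$$\Big|\int_\Gamma VW^2\Big|\lesssim\big(\|V\|_*\|W\|_6+\|V\|_{H^1}\|W\|_*\big)\|W\|_{H^1}. \tag{7}$$

**Proof of (6).** We estimate $\int\zeta V^3$ in one cylinder, with $m_1,m_2$ taken for $\varphi=V$. The maximum principle gives $|u|\lesssim1$. Hence, on a vertical segment of length $s$ in $\Pi\setminus\Gamma$, one-dimensional interpolation gives

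$$|\partial_zu|\lesssim s^{-1}+m_2^{1/2}. \tag{8}$$

By Lemma 3.1, any integrand of size $O(m_1(1+m_2))$ is acceptable. If there is one sheet, then $|V|\lesssim m_1$ and $V^2\lesssim1+m_2$, and we are done.

In a neck, put

$$g=\frac{H_2-H_1}{h}=\int_0^1\partial_zu(x',f_1+sh)\,ds,\qquad a_i=(\partial_zu^-)_i,\qquad b_i=(\partial_zu^+)_i-g .$$

Then $V_1=J_1(g+b_1-a_1)$ and $V_2=-J_2(g+b_2-a_2)$. The functions $g,a_i,b_i$ are $O(m_1)$, and

$$h|g|\lesssim1,\qquad|\nabla g|\lesssim m_2,\qquad|b_i|\le hm_2,\qquad a_i^2+b_i^2\lesssim1+m_2 .$$

The last bound for $a_i$ is (8). For $b_i$ it follows from $|b_i|\le hm_2$ if $h^2m_2\le1$, and from (8) otherwise. Since also $g^2|b_i|\lesssim m_1m_2$, we get

$$(g+b_i-a_i)^3=g^3-3g^2a_i+O\big(m_1(1+m_2)\big).$$

Lemma 3.3 with $U=u$ bounds the contribution of $g^2a_i$ by

$$C\|\zeta_iJ_i^3g^2\|_{W^{1,3/2}}\lesssim\|V\|_6\|V\|_{H^1}.$$

There remains $\int(\zeta_1J_1^4-\zeta_2J_2^4)g^3\,dx'$. We have $J_2^4-J_1^4=Y\cdot\nabla h$ with the Lipschitz field $Y=(J_1^2+J_2^2)(\nabla f_1+\nabla f_2)$. So this integral equals

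$$\int(\zeta_1-\zeta_2)J_1^4g^3\,dx'+\int h\operatorname{div}(\zeta_2g^3Y)\,dx' .$$

Because $h|g|\lesssim1$, both integrands are $O(m_1^2+m_1m_2)$. This proves (6).

**Proof of (7).** Let $\psi$ be a function on $\Gamma$ supported in the part $|x'|\le r$ of $\Pi$. We claim that, for $\varphi$ of mean zero,

$$\Big|\int_\Gamma\varphi\psi\Big|\lesssim\|\varphi\|_*\Big(\|\psi\|_{W^{1,3/2}}+\big\|h^{-1/2}(\psi_1-\psi_2)\big\|_2\Big), \tag{9}$$

where the last term is absent if there is one sheet.

Since $W^{1,3/2}\subset H^{1/2}$ in dimension $d-1\le2$, each $\psi_i$ has an extension $\Psi_i(x',s)$ to $s>0$ with $\|\Psi_i\|_{H^1}\lesssim\|\psi\|_{W^{1,3/2}}$. Define $\Psi=\Psi_1(x',f_1-z)$ below the gap and $\Psi=\Psi_2(x',z-f_2)$ above it. In the gap, let

$$\Psi=(1-\theta)\Psi_1(x',z-f_1)+\theta\,\Psi_2(x',f_2-z),\qquad\theta=(z-f_1)/h .$$

There $|\nabla\theta|\lesssim1/h$, and

$$|\Psi_1(x',z-f_1)-\Psi_2(x',f_2-z)|^2\lesssim|\psi_1-\psi_2|^2+h\sum_i\int_0^\infty|\partial_s\Psi_i|^2ds .$$

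For one sheet take $\Psi=\Psi_1(x',|z-f_1|)$. After a cutoff in $\Pi$, the $H^1$-norm of $\Psi$ is controlled by the bracket in (9). The claim follows from $\int_\Gamma\varphi\psi=\int\nabla\mathcal S\varphi\cdot\nabla\Psi$.

For one sheet we apply (9) with $\varphi=V$ and $\psi=\zeta W^2$. In a neck we have the identity

$$\int_\Gamma\zeta VW^2=\int_\Gamma V\psi+\int_\Gamma W\psi',$$

where

$$\psi_1=\psi_2=\zeta_1W_1^2,\qquad\psi_1'=\frac{J_2}{J_1}\zeta_1V_2(W_2-W_1),\qquad\psi_2'=V_2(\zeta_2W_2-\zeta_1W_1).$$

Here $|\psi_1'-\psi_2'|\lesssim\sqrt h\,|V_2|(|W_1|+|W_2|)$. Now (9) and Hölder's inequality give (7). □

We now prove Proposition 2.1. Along normal trajectories, $\dot H=-\Delta_\Gamma V-|A|^2V$ and $\partial_tu^\pm=\dot H-V\partial_\nu u^\pm$. Differentiating the Dirichlet integral in each phase, as in [1, 6, 8], we obtain

$$D'=-2\int_\Gamma\big(|\nabla_\Gamma V|^2-|A|^2V^2\big)+\int_\Gamma V\big((\partial_\nu u^+)^2-(\partial_\nu u^-)^2\big).$$

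The last integral is $\int V^3+2\int V^2\partial_\nu u^-$. By (6) and Lemma 3.3,

$$D'+2\|V\|_{H^1}^2\lesssim\|V\|_6\big(1+\|V\|_{H^1}\big).$$

Lemma 3.2 turns this into $D'+\|V\|^2_{H^1}\le C(1+D)$, and Gronwall's inequality completes the proof. □

## 4 Estimates of time derivatives

Let $\iota:M\to\mathbb T^d$ be a smooth closed immersed hypersurface with unit normal $N$, area element $d\mu$ and $|A_M|\le K$. For $|s|\le1/(4K)$ we define $\Phi$ by

$$\Phi(x,\rho)=\iota(x)+sN(x),\qquad\rho=\int_0^s\det(I+s'A_M)\,ds' .$$

This map has unit Jacobian.

In this section the solution is admissible with contact modulus $\omega$ on an interval $[t_0,T')$ of length at most one. We assume that $\Gamma_t$ is parametrized by the embedding $X=\Phi(\cdot,\rho(t,\cdot))$, that $N$ points out of $E_t$, and that $\|\rho(t)\|_{C^2}\le K_1$. Constants may now depend on $M,K,K_1,\omega$.

Write $\rho_j=\partial_t^j\rho$ and $d\sigma=L(x,\rho,\nabla\rho)\,d\mu$. For a function $g$ on $M$, let $\hat g=g/L$, viewed on $\Gamma_t$, and let $\|g\|_*=\|\hat g\|_*$. Then $\hat\rho_1=V$, and $\int\rho_j\,d\mu=0$ for $j\ge1$. For a multi-index $\alpha$ put

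$$S_\alpha g=(\partial^\alpha\mathcal S\hat g)^-\circ X,\qquad S=S_0,\qquad S'=(S_{e_1},\dots,S_{e_d}).$$

The operator $S$ is symmetric for the product $\langle\cdot,\cdot\rangle$ of $L^2(d\mu)$, and $\langle Sg,g\rangle=\|g\|_*^2$. The trace theorem gives $\|Sg\|_4\lesssim\|g\|_*$. The flow (1) becomes

$$S\rho_1+\mathcal H(\rho)=c(t),\qquad\mathcal H(\rho)=H\circ X=-\operatorname{div}L_{\nabla\rho}+L_\rho . \tag{10}$$

We never invert $S$, whose inverse degenerates as the gap closes. Spatial regularity comes from $\mathcal H$ instead.

The linearization of $\mathcal H$ has the form $\mathcal Lg=-\operatorname{div}(a\nabla g)+bg$, with $a$ Lipschitz and uniformly elliptic and $b$ bounded. Thus, for $1<q<\infty$ and every constant $c_0$,

$$\langle\mathcal Lg,g\rangle\ge c\|g\|_{H^1}^2-C\|g\|_2^2,\qquad\|g\|_{W^{2,q}}\lesssim\|\mathcal Lg-c_0\|_q+\|g\|_q . \tag{11}$$

In the second inequality, $c_0$ is estimated by integrating over $M$.

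**Lemma 4.1** *(i) For $1<q<\infty$, the operator $S_\alpha$ is bounded on $L^q$ if $|\alpha|\le1$, and from $W^{1,q}$ to $L^q$ if $|\alpha|=2$.*

*(ii) For $l\ge1$ and $|\alpha|\le l+1$, it is bounded from $H^l$ to $H^{l+1-|\alpha|}$. If $l\ge2$, the bound also depends on $\|\rho\|_{H^{l+2}}$.*

*(iii) For $l\ge1$, a bound on $\|\rho_1\|_{H^l}$ implies a bound on $\|\rho\|_{H^{l+3}}$.*

**Proof.** Part (i) follows from Lemma 3.1. In (ii), the functions $\nu$, $L$ and $\nabla X$ are bounded in $C^1$, and in $H^{l+1}$ if $l\ge2$. So they are multipliers of $H^i$ for $i\le l$. Repeated use of (5) gives $\|S_\alpha g\|_2\le C\|g\|_{H^l}$ for $|\alpha|\le l+1$. Then (ii) follows by descending induction on $|\alpha|$ from $\nabla S_\alpha g=\sum_j\nabla X^jS_{\alpha+e_j}g$.

For (iii), note that $\mathcal H$ is quasilinear elliptic and $\rho$ is bounded in $C^2$. The standard estimate $\|\rho\|_{H^{i+2}}\le C_i(1+\|\mathcal H(\rho)\|_{H^i})$ therefore holds. We combine it with (10) and (ii) successively for the indices $1,\dots,l$. □

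Differentiating the potential inside $E_t$ and taking traces, we find

$$\partial_t(S_\alpha g)=S_\alpha\partial_tg+\sum_j\Big(\partial_tX^j\,S_{\alpha+e_j}g-S_{\alpha+e_j}(g\,\partial_tX^j)\Big). \tag{12}$$

Let $Z=\partial_\rho\Phi$, so that $\partial_tX=\rho_1Z$ and $Z\cdot\nu=1/L$. Then $(\partial_tS)g=B(\rho_1,g)$, where

$$B(g_1,g_2)=g_1Z\cdot S'g_2-S'\cdot(g_1g_2Z).$$

By the jump relations, the adjoint of $S'$ is minus the corresponding exterior trace. Hence

$$\langle B(g_1,g_2),g_3\rangle=\int_Mg_1Z\cdot\big(g_3S'g_2+g_2S'g_3\big)\,d\mu-\int_\Gamma\hat g_1\hat g_2\hat g_3\,d\sigma . \tag{13}$$

We differentiate (10) $k$ times in $t$:

$$S\rho_{k+1}+\mathcal L\rho_k+N_k+F_k=c_k(t). \tag{14$_k$}$$

The remainders have the following structure, by (12) and induction.

- $N_k=\partial_t^k(S\rho_1)-S\rho_{k+1}$ is a sum of terms $P\,S_\alpha Q$ with $1\le|\alpha|\le k$. Here $P$ and $Q$ are monomials in $\rho_1,\dots,\rho_k$ with coefficients smooth in $(x,\rho)$. Together they have at least $|\alpha|+1$ factors, whose indices add up to $k+1$. So each index is at most $k+1-|\alpha|$.
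- $F_k=\partial_t^k\mathcal H(\rho)-\mathcal L\rho_k$ equals $\operatorname{div}F_k'+F_k''$. Here $F_k'$ and $F_k''$ are sums of monomials in $\rho_j,\nabla\rho_j$, $1\le j<k$, whose indices add up to $k$. Their coefficients are smooth in $(x,\rho,\nabla\rho)$. In particular $F_1=0$.

**Proposition 4.2** *If $\|\rho_1(t_0)\|_*+\|\rho_2(t_0)\|_*\le\Lambda$, then*

$$\sup_{[t_0,T')}\big(\|\rho\|_{H^4}+\|\rho_1\|_{W^{2,4}}+\|\rho_2\|_*\big)+\int_{t_0}^{T'}\|\rho_2\|_{H^1}^2\,dt\le C(M,K,K_1,\omega,\Lambda).$$

**Proof.** Let $v=\rho_1$, $w=\rho_2$ and $\mathcal E=1+\|w\|_*^2$. Constants may depend on $\Lambda$. Proposition 2.1 bounds $\|v\|_*$ and $\int\|v\|_{H^1}^2dt$.

We test $(14_1)$ with $v$. Here $N_1=B(v,v)$, and (13), (6) and Lemma 3.3 give $|\langle N_1,v\rangle|\lesssim\|v\|_6(1+\|v\|_{H^1})$. Also $|\langle Sw,v\rangle|\le\|w\|_*\|v\|_*$. By (11) and Lemma 3.2 we get the first of the bounds

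$$\|v\|_{H^1}^2\lesssim\mathcal E^{1/2},\qquad\|v\|_{W^{2,4}}\lesssim\mathcal E^{1/2}. \tag{15}$$

The second follows from the first, $(14_1)$ and (11), since $\|Sw\|_4\lesssim\|w\|_*$ and $\|N_1\|_4\lesssim\|v\|_8^2$.

Next, $N_2=2B(v,w)+B(w,v)+\widetilde N$. Up to Lipschitz coefficients, $\widetilde N$ consists of terms $v^iS_\alpha(v^{3-i})$ with $0\le i\le2$ and $|\alpha|\le2$. Testing $(14_2)$ with $w$ gives

$$\mathcal E'+2\langle\mathcal Lw,w\rangle=-3\langle B(v,w),w\rangle-2\langle B(w,v),w\rangle-2\langle\widetilde N+F_2,w\rangle .$$

By (13), the two terms with $B$ are combinations of

$$\int_Mw^2Z\cdot S'v\,d\mu,\qquad\int_Mvw\,Z\cdot S'w\,d\mu,\qquad\int_\Gamma V\hat w^2\,d\sigma .$$

We apply Lemma 3.3 to the first two integrals and (7) to the third. Each is bounded by

$$C\big(\|w\|_6+\|v\|_{H^1}\mathcal E^{1/2}\big)\|w\|_{H^1}.$$

Lemma 4.1(i), Hölder's inequality and (15) give

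$$\|\widetilde N\|_{3/2}\lesssim\|v\|_{12}^2\|v\|_{H^1}\lesssim\|v\|_{H^1}\mathcal E^{1/2},$$

$$\|F_2\|_{H^{-1}}\lesssim\|v\|_{W^{1,4}}^2\lesssim\|v\|_{H^1}\|v\|_{H^2}\lesssim\|v\|_{H^1}\mathcal E^{1/2}.$$

Using (11) and Lemma 3.2 once more, we arrive at

$$\mathcal E'+c\|w\|_{H^1}^2\le C\big(1+\|v\|_{H^1}^2\big)\mathcal E . \tag{16}$$

The coefficient on the right is integrable in time. Gronwall's inequality, (15) and Lemma 4.1(iii) finish the proof. □

**Proposition 4.3** *The function $\rho$ extends smoothly to $[t_0,T']\times M$, and $\nabla u$ is bounded on $[t_0,T')\times\mathbb T^d$.*

**Proof.** Since $W^{2,4}(M)\subset C^1(M)$, the bound on $\nabla u=-\nabla\mathcal SV$ follows from Proposition 4.2 and Lemma 3.1. For smoothness we prove, for all $k\ge1$,

$$\rho_j\in L^\infty_tH^{k+2-j}\ \ (0\le j\le k),\qquad\|\rho_{k+1}\|_*\in L_t^\infty,\qquad\rho_{k+1}\in L^2_tH^1. \tag{17$_k$}$$

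Constants may now depend on $k$ and on the solution. The case $k=1$ is Proposition 4.2. Assume $(17_k)$. Then $\rho\in L_t^\infty H^{k+4}$ by Lemma 4.1(iii), so Lemma 4.1(ii) is available for $l\le k+2$. Recall that $H^l(M)$ is an algebra for $l\ge2$. Put $v=\rho_{k+1}$, $w=\rho_{k+2}$ and $\mathcal E=1+\|w\|_*^2$.

*Step 1: elliptic estimate.* A term of $N_{k+1}$ that contains $v$ has $|\alpha|=1$, and its only other factor is $\rho_1$. In the other terms all factors are bounded in $H^{\max(2,|\alpha|)}$. Hence $\|N_{k+1}\|_2\lesssim1+\|v\|_2$.

Each term of $F_{k+1}$ contains at most one second derivative. A factor of index $k$ is accompanied only by a factor of index one. Moreover $\rho_1$ is bounded in $W^{2,4}$, and $\rho_j$ is bounded in $H^3$ for $j<k$. Hence $\|F_{k+1}\|_2\lesssim1$. Now $(14_{k+1})$, (11) and Lemma 3.2 give

$$\|v\|_{H^2}\lesssim\mathcal E^{1/2}. \tag{18}$$

*Step 2: energy estimate.* The terms of $N_{k+2}$ that contain $w$ are $O(\|w\|_2)$ in $L^2$, and so is $B(\rho_1,w)$. The terms that contain $v$ have either $|\alpha|=1$ and the other factor $\rho_2$, or $|\alpha|\le2$ and two factors $\rho_1$. They are $O(\|v\|_{H^1}+\|v\|_4^2)$, where the square occurs only for $k=1$. In the remaining terms all factors are bounded in $H^{\max(2,|\alpha|-1)}$, so these terms are bounded in $L^2$.

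In $F'_{k+2}$ and $F''_{k+2}$, a factor $v$ or $\nabla v$ is multiplied by a bounded function. All other factors are bounded in every $L^q$, $q<\infty$. Thus $\|F_{k+2}\|_{H^{-1}}\lesssim1+\|v\|_{H^1}$. Testing $(14_{k+2})$ with $w$ gives

$$\mathcal E'+c\|w\|_{H^1}^2\lesssim\|w\|_2^2+1+\|v\|_{H^1}^4 .$$

By Lemma 3.2 and (18), this implies (16) for the present $v,w,\mathcal E$. Hence $\mathcal E$ is bounded, $w\in L_t^2H^1$ and $v\in L_t^\infty H^2$.

*Step 3: lower time derivatives.* Let $1\le j\le k$ and $s=k-j$. We check that $\mathcal L\rho_j-c_j$ is bounded in $H^{s+1}$, using $(14_j)$. First, $\rho_{j+1}$ is bounded in $H^{s+1}$, and so is $S\rho_{j+1}$. The factors in a term of $N_j$ are bounded in $H^{s+1+|\alpha|}$, so $N_j$ is bounded in $H^{s+2}$. Finally, $F_j$ involves only $\rho_i$ with $i<j$, which are bounded in $H^{s+3}$. Elliptic regularity now gives $\rho_j\in L^\infty_tH^{s+3}$. This proves $(17_{k+1})$. □

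## 5 Proof of Theorem 2.2

We first show that (4) provides a contact modulus independent of $t$. Given $\varepsilon>0$, choose a smooth field $\xi$ with $|\xi|\le1$ and $\int_{E_T}\operatorname{div}\xi\ge\operatorname{Per}(E_T)-\varepsilon$. By (4), for $t$ close to $T$,

$$\int_{\Gamma_t}(1-\xi\cdot\nu)\,d\sigma\le2\varepsilon .$$

In a neck, $|\nu_1+\nu_2|\lesssim\sqrt h$ by (3). If $s$ is small, the values of $1-\xi\cdot\nu$ on the two sheets therefore add up to at least one over $\{h<s\}$. So this set has measure at most $2\varepsilon$. On the remaining compact time interval, $h$ has a positive lower bound. This gives the modulus. Proposition 2.1 now shows that $\int_0^T\|V\|_{H^1}^2dt<\infty$.

Next we write $\Gamma_t$ as a graph over $M=\Gamma_{t_0}$, with $t_0$ close to $T$. The map $(x,s)\mapsto x+s\nu(x)$ is a local diffeomorphism on $M\times\{|s|<1/(2K)\}$. We give this manifold the flat pulled back metric and lift $\Gamma_t$ to it.

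For $t$ near $t_0$ the lift is a graph $s=f(t,x)$. As long as $|f|\le1/(4K)$ and $|\nabla f|\le1$, we have $|\partial_tf|\le C(K)|V|$. Thus $\|f\|_2\le C(T-t_0)^{1/2}$, with $C$ independent of $t_0$. Since $f$ is Lipschitz, $\|f\|_\infty$ is small when $T-t_0$ is small. The restriction of $s$ to the lift has Hessian bounded by $C(K)$, so its gradient is at most $C(K)\|f\|_\infty^{1/2}$. Hence $|\nabla f|$ is small as well.

By continuity, the graph representation persists on $[t_0,T)$ if $t_0$ is close enough to $T$. We fix such a $t_0$. The curvature bound then gives $\|\rho\|_{C^2}\le K_1$. Proposition 4.3 yields (2) and the smooth extension. If $X(T,\cdot)$ were injective, local existence would continue the solution beyond $T$. □

**Proof of Corollary 2.3.** By (2), $|H_1-H_2|\le Ch$ in every neck, and this inequality persists at $t=T$. At a contact point $h$ vanishes together with its gradient. This proves (i).

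For (ii), note that (4) was used only to obtain a contact modulus. In a neck, the field $Y=\nabla f_2/J_2-\nabla f_1/J_1$ satisfies

$$\operatorname{div}Y=H_1+H_2\ge2\kappa,\qquad|Y|\lesssim\sqrt h\quad\text{for }|x'|<3r .$$

Let $\theta=(1+h/s)^{-\gamma}$ with $0<\gamma\le1/2$. Let $\chi\ge0$ be a cutoff supported in $|x'|<3r$ and equal to one for $|x'|<2r$. Integration by parts and (3) give

$$2\kappa\int\chi\theta\le Cs^\gamma+C\gamma\int\chi\theta .$$

For small $\gamma$ we obtain the modulus $\omega(s)=Cs^\gamma$. Finally, convex particles with bounded curvature are admissible by Blaschke's rolling theorem. □

## 6 Proof of Theorem 2.4

*Step 1: flattening the tips.* Fix $r_0\ll R$ such that, for $|x'|,|z|<3r_0$,

$$E^*=\{|z|>f_*(x')\},\qquad f_*=R-\sqrt{R^2-|x'|^2}.$$

For small $\varepsilon$, intersect the upper ball with the ball of radius $2R$ whose lowest point is $\frac{\varepsilon^2}{8R}e_d$. The two spheres meet at $|x'|\approx\varepsilon/\sqrt2$.

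We round this edge by taking a regularized maximum of the two defining functions $(|x-x_i|^2-R_i^2)/(2R_i)$, where $x_i$ and $R_i$ are the centers and radii. In the intersection their gradients have length at most one, and their Hessians are at least $I/(2R)$. The regularized maximum inherits both bounds.

The result is a smooth radial graph $f_\varepsilon$ with principal curvatures at least $1/(2R)$. It is a sphere of radius $2R$ for $|x'|\le\varepsilon/2$, and it equals $f_*$ for $|x'|\ge\varepsilon$. Uniformly in $\varepsilon$,

$$\frac{|x'|^2}{4R}\le f_\varepsilon(x')-f_\varepsilon(0)\le C|x'|^2 .$$

Let $\chi$ be a cutoff equal to one for $|x'|\le r_0$ and supported in $|x'|<2r_0$. For $0\le\delta<\varepsilon^2/64$, define $\Gamma^\delta$ by replacing $f_*$ on both caps with

$$f^\delta=f_\varepsilon+\big(\delta/2-f_\varepsilon(0)\big)\chi .$$

This hypersurface is embedded for $\delta>0$. It is $C^1$-close to $\partial E^*$ for small $\varepsilon$. If $E^*$ consists of two balls, both components are uniformly convex.

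*Step 2: flux from inside the particles.* We show that the flattened tips bulge outwards; this is the mechanism of the loss of convexity in [21]. Let $H_0=(d-1)/(2R)$, and let $u$ be the potential of $\Gamma^\delta$. The mean curvature, and hence $u$, has a lower bound independent of $\varepsilon$ and $\delta$.

So, for a fixed large $C_0$, the harmonic function

$$y=u-H_0+C_0(z-\delta/2)$$

is nonnegative in the convex cap $\{|x'|<r_0,\ f^\delta<z<\delta/2+r_0^2/(8R)\}$. On the part $\varepsilon<|x'|<2\varepsilon$ of its lower boundary, $y\ge H_0$. This part has harmonic measure at least $c>0$ at the point at height $\varepsilon$ above the tip, so $y\ge c$ there.

The ball of radius $\varepsilon$ about that point lies in the cap and touches the tip, where $y=0$. Harnack's inequality in this ball gives $\partial_zy\ge c/\varepsilon$ at the tip. We fix $\varepsilon$ so small that

$$-\partial_\nu u^-\ge2\quad\text{at both tips, for all small }\delta. \tag{19}$$

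*Step 3: the field in the gap.* For $|x'|<\varepsilon/2$, the function $u-H_0$ vanishes on both walls of the gap. Such functions are exponentially small [20], and here a barrier suffices.

Let $|x_0'|<\varepsilon/8$ and $\lambda=(\delta+|x_0'|^2)^{1/2}$. Over the disk $|x'-x_0'|<\lambda$ the width of the gap is at most $\beta=C\lambda^2$. There we compare $\pm(u-H_0)$ with the positive harmonic function

$$Ce^{-\lambda/(2\beta)}\cos(z/\beta)\sum_{j<d}\cosh\big((x_j-x_{0j})/\beta\big).$$

This gives $|u(x_0',z)-H_0|\le Ce^{-c/\lambda}$. Boundary Schauder estimates at the scale $\lambda^2$ then give $|\nabla^ku^+|\le C_k\lambda^{-2k}e^{-c/\lambda}$ for $k\ge1$.

Elsewhere both phases are uniformly smooth. So $V$ is bounded in every $C^k(\Gamma^\delta)$ as $\delta\to0$. By (19), $V\ge3/2$ at both tips for small $\delta$.

*Step 4: the initial energy.* Take $M=\Gamma^0$ as the reference immersion, and let $x_\pm\in M$ be the two preimages of the origin. Then $\Gamma^\delta$ is a graph over $M$, and $\rho\to0$ in $C^\infty$ as $\delta\to0$. At $t=0$, equation $(14_1)$ reads

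$$S\rho_2=c_1-\mathcal L\rho_1-B(\rho_1,\rho_1).$$

By Step 3 and Lemma 4.1, the function $\mathcal L\rho_1+B(\rho_1,\rho_1)$ is bounded in $C^1(M)$. As a function on $\Gamma^\delta$ it is even in $z$. It is therefore uniformly Lipschitz for the distance of $\mathbb T^d$, and it has a uniformly Lipschitz extension to $\mathbb T^d$. Since $\mathcal S\hat\rho_2$ is harmonic off $\Gamma^\delta$, Dirichlet's principle bounds $\|\rho_2\|_*$.

Thus there is $\Lambda$ such that, for all small $\delta>0$,

$$\|\rho_1(0)\|_*+\|\rho_2(0)\|_*<\Lambda,\qquad\rho_1(0,x_\pm)>1. \tag{20}$$

*Step 5: collision.* The caps of $M$ are uniformly convex, and $M$ is embedded away from the origin. Hence there are $\eta$, $K$ and $C$ such that every embedded graph with $\|\rho\|_{C^2}\le\eta$ bounds an admissible set with contact modulus $C\sqrt s$. We choose $\eta$ so small that the caps of any graph with $\|\rho\|_{C^2}\le\eta$ are uniformly convex, and that it can meet itself only on them. In the case of two balls we also require both components to be uniformly convex.

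Consider any embedded initial graph, symmetric or not, that satisfies (20) and $\|\rho(0)\|_{C^2}<\eta/2$. Proposition 4.2 applies as long as $t<\min(T,1)$ and $\|\rho\|_{C^2}\le\eta$. It bounds $\rho$ in $H^4$ and $\rho_1$ in $C^1$. It also gives

$$\|\rho(t)-\rho(0)\|_\infty\le Ct,\qquad\|\rho_1(t)-\rho_1(0)\|_2\le C\sqrt t .$$

By interpolation there is $t_1>0$, independent of the data, such that

$$\|\rho(t)\|_{C^2}<\eta,\qquad\rho_1(t,x_\pm)\ge\tfrac12\qquad\text{for }t<\min(T,t_1).$$

Let $\mathcal U$ be the set of embedded initial graphs that satisfy (20) and

$$\|\rho(0)\|_{C^2}<\min(\eta/2,\ t_1/4).$$

It contains $\Gamma^\delta$ for small $\delta$. It is open in $C^\infty$, because $\rho_1(0)$ and $\rho_2(0)$ are obtained from Dirichlet problems and depend continuously on an embedded interface.

Suppose that $T>t_1/2$ for some data in $\mathcal U$. Then $\rho(t_1/2,x_\pm)>0$. On the $z$-axis the upper cap would lie below the lower one, so the caps would intersect. Hence $T\le t_1/2$.

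Proposition 4.3 now gives (2) and smoothness up to $T$. Since $T$ is maximal, the caps touch at that time. Their gap is nonnegative and uniformly convex, so it vanishes at exactly one point. This point is within $C\sqrt{t_1}$ of the origin, because $\|\rho(T)\|_\infty\le Ct_1$. There $\rho_1\ge\frac12-C\sqrt{t_1}$ on both sheets, which is positive if $t_1$ was chosen small. □
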